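\documentclass[10pt]{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\lambda}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Newt}{Newt}
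\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On Newton polytopes of monotone tori in Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D12. Secondary: 14J45, 14M25, 14D06.}

\begin{abstract}
We prove that a Fano manifold of complex dimension at least two which has one toric Fano degeneration has infinitely many. It follows that such a manifold contains infinitely many monotone Lagrangian tori, pairwise inequivalent under symplectomorphisms. The tori are told apart by counting lattice points in the Newton polytopes of their disk potentials, taken in characteristic two. No cluster structure, torus action or explicit mutation sequence is assumed.
\end{abstract}

\maketitle

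\section{Introduction}\label{sec:intro}

The purpose of this article is to show that the infinitely many monotone Lagrangian tori of $\C\bP^2$ are an instance of a general phenomenon: a single toric degeneration of a Fano manifold forces the existence of infinitely many. To distinguish the resulting tori we follow the strategy used by O.~Capovilla-Searle and R.~Casals \cite{CSC} for Lagrangian fillings. One records a mod $2$ count of holomorphic disks as a Laurent polynomial, determines only the vertices of its Newton polytope, and shows that the number of lattice points is unbounded. In \cite{CSC} the growth comes from iterating a Legendrian loop. A general Fano manifold comes with nothing to iterate, and we obtain the growth from a maximum principle instead.

\subsection{Scientific context}
The toric Fano degenerations of $\C\bP^2$ are the weighted projective planes indexed by Markov triples \cite{HP}. S.~Galkin and A.~Usnich \cite{GU} predicted that they give distinct monotone tori. R.~Vianna \cite{V1} constructed these tori and distinguished them by the convex hull of the boundaries of their Maslov $2$ disks. The other del Pezzo surfaces were treated in \cite{V2,PT}, and $\R^6$ in \cite{Aur}.

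In higher dimensions, infinite families have been found in Fano manifolds with additional structure. Tori in surfaces can be lifted through symplectic reduction, as in \cite{CHW} for $\C\bP^n$, or from divisors, as in \cite{DTVW}. Y.~Cho, M.~Kim, Y.~Kim and E.~Park \cite{CKKP} gave a criterion for manifolds with a suitable cluster structure of infinite type, and verified it for full flag manifolds outside the types $A_1,\ldots,A_4$ and $B_2$. Each of these constructions starts from a known infinite mutation pattern.

For general Fano manifolds, S.~Galkin and G.~Mikhalkin \cite{GM} associate a monotone torus to a toric Fano degeneration and identify its Newton polytope. This yields as many tori as there are known degenerations. For the moduli spaces of rank two bundles on a curve, for instance, it yields one torus for each trivalent graph of the given genus \cite{BGM,GM}. The question left open is whether the supply of degenerations, and of tori, is always infinite once it is non-empty.

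\subsection{Main results}
A Fano manifold $X$ is always equipped with a K\"ahler form in the class $c_1(X)$. By a toric degeneration we mean a $\Q$-Gorenstein degeneration to a normal toric Fano variety, whose singularities are otherwise arbitrary; see Definition \ref{def:deg}. The disk potential of a monotone torus $L$ is denoted by $W_L\in\Z_2[H_1(L;\Z)]$.

\begin{thm}\label{thm:main}
Let $X$ be a Fano manifold of complex dimension $n\geq2$ which admits a toric degeneration. Then there are monotone Lagrangian tori $L_1,L_2,\ldots\subset X$ such that the number of lattice points in the Newton polytope of $W_{L_i}$ is strictly increasing in $i$.

In particular, no symplectomorphism of $X$ takes $L_i$ to $L_j$ for $i\neq j$.
\end{thm}

Theorem \ref{thm:main} rests on the following algebraic statement, whose proof occupies most of the article.

\begin{thm}\label{thm:deg}
Let $\pi$ be a toric degeneration of a Fano manifold of dimension $n\geq2$. Then infinitely many pairwise non-isomorphic toric Fano varieties are central fibers of toric degenerations whose smooth fibers all occur among the smooth fibers of $\pi$.
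\end{thm}

Thus, in dimension at least two, the number of toric degenerations of a Fano manifold is either zero or infinite. Both theorems fail for $\C\bP^1$. Known constructions of a single degeneration now give the following.

\begin{cor}\label{cor:examples}
Each of the following manifolds contains infinitely many monotone Lagrangian tori up to symplectomorphism:
\begin{itemize}
\item[(i)] the moduli space of stable rank two bundles with fixed determinant of odd degree on a curve of genus $g\geq2$;
\item[(ii)] every spherical Fano manifold of dimension at least two, in particular every flag manifold $G/P\neq\C\bP^1$ of positive dimension, in any Lie type;
\item[(iii)] every Fano threefold of Picard rank one.
\end{itemize}
\end{cor}

The proof of Theorem \ref{thm:deg} is by contradiction and does not list the degenerations. We regard the general fiber as a variety over a valued field, and choose a general anticanonical divisor specializing to the toric boundary. The toric models of this pair are organized into polyhedral chambers. If there were finitely many toric varieties, there would be finitely many chambers. Two maximum principles then show that the pair already degenerates to a toric pair when the valuation of the ground field is forgotten. A Jacobian estimate shows that this is impossible for a general divisor on a smooth variety.

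\section{Preliminaries on toric degenerations}\label{sec:prelim}

In this section we fix notation, recall how a degeneration produces a torus, and describe degenerations in terms of multiplication tables.

\subsection{Polytopes and degenerations}\label{ssec:polytopes}
Let $M\cong\Z^n$ and $N$ be dual lattices, and let $T$ be the torus with character lattice $M$. The letter $P$ denotes a lattice polytope in $N_\R$ with the origin in its interior. Two such polytopes are \emph{equivalent} if they differ by $\GL(N)$. Set
$$\Delta_P=\{m\in M_\R:\pr{v}{m}\geq-1\ \ \forall v\in P\},\qquad
\Gamma_P=\{(m,k)\in M\oplus\Z:\pr{v}{m}+k\geq0\ \ \forall v\in P\}.$$
For $u=(m,k)$ and $\xi\in N_\R$ we write $\deg u=k$ and $\pr{\xi}{u}=\pr{\xi}{m}$. We put $o=(0,1)$.

Over a field $\kk$ of characteristic zero, the semigroup algebra $\kk[\Gamma_P]$, with basis $\chi^u$, is a normal Cohen--Macaulay domain. The interior lattice points of the cone spanned by $\Gamma_P$ form the set $o+\Gamma_P$. Hence $\kk[\Gamma_P]/(\chi^o)$ is reduced, and the canonical module is freely generated by $\chi^o$ times the invariant volume form \cite[Theorem 6.3.5]{BH}.

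The polytope $P$ is \emph{Fano} if its vertices are primitive. The assignment $P\mapsto X_P=\Proj\C[\Gamma_P]$ is a bijection from equivalence classes of Fano polytopes to isomorphism classes of normal toric Fano varieties. In this case $\C[\Gamma_P]$ is the anticanonical ring $\bigoplus_{k\geq0}H^0(X_P,-kK_{X_P})$.

\begin{lemma}[\cite{LZ}]\label{lem:LZ}
For given $n$ and $b$, there are finitely many $\GL(n,\Z)$-classes of lattice polytopes in $\R^n$ which contain the origin in their interior and have at most $b$ lattice points.
\end{lemma}

\begin{definition}\label{def:deg}
A \emph{toric degeneration} of a Fano manifold $X$ is a flat projective morphism $\pi:\cX\to B$ from a normal variety to a smooth pointed affine curve $(B,0)$ such that:
\begin{enumerate}
\item $-K_{\cX/B}$ is $\Q$-Cartier and $\pi$-ample;
\item the fibers $X_b$, $b\neq0$, are smooth, and are deformation equivalent to $X$ through Fano manifolds;
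\item $X_0\cong X_P$ for a Fano polytope $P$.\hfill$\Box$
\end{enumerate}
\end{definition}

By Moser's theorem all the smooth fibers are symplectomorphic to $X$.

\begin{remark}\label{rem:auto}
Suppose that a flat projective family satisfies (2), has a normal toric central fiber, and carries a relatively ample line bundle which agrees with $-rK_{\cX/B}$ away from $X_0$, for some $r>0$. Then it is a toric degeneration. Indeed, $\cX$ is normal because its fibers are, and the two divisor classes differ by a multiple of the prime Cartier divisor $X_0$.\hfill$\Box$
\end{remark}

\subsection{Disk potentials}
Let $L\subset X$ be a monotone Lagrangian torus. For a generic compatible almost complex structure and $\gamma\in H_1(L;\Z)$, let $n_\gamma\in\Z_2$ be the number of holomorphic disks of Maslov index $2$ whose boundary has class $\gamma$ and passes through a generic point of $L$. The Laurent polynomial $W_L=\sum n_\gamma z^\gamma$ is independent of these choices \cite{EP,Aur}. Therefore the number of lattice points of its Newton polytope $\Newt(W_L)$ is invariant under symplectomorphisms of $X$.

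The next statement is due to Galkin and Mikhalkin \cite{GM}; see also \cite{CKKP}. We include a proof because we need it modulo $2$ and with no simplicity assumption on $\Delta_P$.

\begin{prop}\label{prop:newton}
If $X$ has a toric degeneration with central fiber $X_P$, then $X$ contains a monotone Lagrangian torus $L$ with $\Newt(W_L)$ equivalent to $P$.
\end{prop}

\begin{proof}
Let $r$ be sufficiently divisible. Lifting the monomial sections $x_m$, $m\in r\Delta_P\cap M$, of $-rK_{X_0}$ embeds the fibers $X_t$, for small $t$, in a projective space $\bP$. Scale the Fubini--Study form so that lines have area $1/r$. It then restricts to the class $c_1(X_t)$. Let $L_0\subset X_0$ be the orbit of the compact torus on which $\sum|x_m|^2m=0$. It is a Lagrangian torus in the open orbit, and $H_1(L_0;\Z)=N$. Symplectic parallel transport, defined for small $t>0$ on any compact subset of the smooth locus of $X_0$, gives Lagrangian tori $L_t\subset X_t$.

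Consider a holomorphic disk in $\bP$ with boundary on $L_0$, of area $a$ and boundary class $\gamma$. The torus $L_0$ lies in a Lagrangian torus orbit of $\bP$. So the homogeneous coordinates of the disk can be taken to be constant multiples of Blaschke products, of degrees $d_m\geq0$ \cite{CO}. We have $d_m-d_0=\pr{\gamma}{m}$, and
$$ra=\frac{\sum|x_m|^2d_m}{\sum|x_m|^2}=d_0,$$
where $|x_m|$ is evaluated on $L_0$. Thus $d_m=ra+\pr{\gamma}{m}\geq0$ for all $m$, which means that
\begin{equation}\label{eq:area}
\gamma\in aP.
\end{equation}

Now let the disk lie in $X_0$, and let $\gamma=v$ be a vertex of $P$. Then $a=1$ exactly when $d_m=0$ for all $m$ in the facet of $r\Delta_P$ dual to $v$. This says that the disk lies in the smooth toric chart $\C\times(\C^*)^{n-1}$ of the ray through $v$. In that chart $L_0$ is a product of circles, and the disks of class $v$ are the standard disks in the first factor. They have Maslov index $2$ and are regular, and their boundary evaluation map is a diffeomorphism onto $L_0$.

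The Maslov index minus twice the area is a homomorphism on $\pi_2(X_t,L_t)$ which vanishes on spheres, so it depends only on the boundary class. Transporting the standard disks shows that it vanishes on the vertices of $P$. These span $N_\Q$, so $L_t$ is monotone, and its Maslov $2$ disks are those of area $1$.

Take $t_j\to0$ and holomorphic disks of area $1$ in $(X_{t_j},L_{t_j})$. There are diffeomorphisms of $\bP$ converging smoothly to the identity and taking $L_{t_j}$ to $L_0$, so Gromov compactness \cite{Fra} applies in $\bP$. A subsequence has constant boundary class $\gamma$ and converges to a stable disk in $(X_0,L_0)$. Let $a_i$ and $\gamma_i$ be the areas and boundary classes of its non-constant disk components. Then $\sum a_i\leq1$, and \eqref{eq:area} gives $\gamma=\sum\gamma_i\in P$. If $\gamma$ is a vertex, then $\sum a_i=1$ and $\gamma_i=a_i\gamma$. Since $\gamma$ is primitive, there is just one non-constant component. The disks then converge smoothly, after reparametrization, to a standard disk.

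By the implicit function theorem, the following therefore holds for small $t$. No holomorphic disk of area $1$ on $L_t$ has boundary class outside $P$, and for each vertex there is exactly one through any given point, cut out transversely. Disks of area $1$ with non-zero boundary class cannot bubble, because all areas are integers. So both statements persist under a small generic perturbation of the complex structure of $X_t$, and $\Newt(W_{L_t})=P$.
\end{proof}

\subsection{Limits of anticanonical rings}\label{ssec:limits}
From now on we fix a toric degeneration $\pi:\cX\to B$ with central fiber $X_{P_0}$, and set $\cR_k=\pi_*\cO(-kK_{\cX/B})$ and $\cR=\bigoplus_{k\geq0}\cR_k$. The variety $\cX$ is klt by inversion of adjunction, so $\cO(-kK_{\cX/B})$ is Cohen--Macaulay \cite[Theorem 5.50, Corollary 5.25]{KM}. It therefore restricts to $\cO(-kK_{X_0})$ on $X_0$. By Kawamata--Viehweg vanishing and base change, $\cR_k$ is locally free, of some rank $\delta_k$, and the fiber of $\cR$ at any $b\in B$ is the anticanonical ring of $X_b$.

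Given a graded algebra whose pieces have dimensions $\delta_k$, and bases of the pieces of degrees $1,\ldots,d$, the structure constants in these degrees form a point of an affine space $\bA_d$. We call this point a \emph{table}. Let $Z_d\subset\bA_d$ be the Zariski closure of the set of tables of the anticanonical rings of the $X_b$, $b\neq0$, in all bases. It is invariant under change of bases.

\begin{definition}
A \emph{pair} over a field $\kk\supset\C$ consists of a commutative graded $\kk$-algebra $R=\bigoplus_{k\geq0}R_k$ and an element $s\in R_1$, such that $\dim R_k=\delta_k$ for all $k$ and the tables of $R$ lie in $Z_d(\kk)$ for all $d$. We denote by $\cP$ a set of representatives for the equivalence classes of polytopes $P$ such that $(\C[\Gamma_P],\chi^o)$ is a pair.\hfill$\Box$
\end{definition}

We say that $\Gamma_P$ is \emph{presented in degree $d$} if it is presented by generators $x_u$, $1\leq\deg u\leq d$, and relations $x_ux_{u'}=x_{u+u'}$, $\deg(u+u')\leq d$. This holds for all large $d$.

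\begin{lemma}\label{lem:realize}
Every $P\in\cP$ is Fano, and $X_P$ is the central fiber of a toric degeneration whose smooth fibers occur among those of $\pi$.
\end{lemma}

\begin{proof}
Choose $d$ such that $\cR$ is generated in degrees at most $d$ and $\Gamma_P$ is presented in degree $d$. Since the table of $\C[\Gamma_P]$ lies in $Z_d$, curve selection gives a smooth pointed affine curve $(B',0)$, a morphism $B'\setminus0\to B\setminus0$, and bases of the pullbacks of $\cR_1,\ldots,\cR_d$, whose table extends over $0$ with value the table of $\C[\Gamma_P]$.

Let $\cR'$ be the $\cO(B')$-algebra generated by these bases. Each $\cR'_k$ is finitely generated and torsion free, hence locally free of rank $\delta_k$. The fiber of $\cR'$ at $0$ is a quotient of $\C[\Gamma_P]$ with the same graded dimensions, so it equals $\C[\Gamma_P]$. By Remark \ref{rem:auto}, $\Proj\cR'\to B'$ is a toric degeneration.

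Suppose that a vertex $v$ of $P$ is divisible by $a>1$. All lattice points on the facet $\pr{v}{m}+k=0$ then have degree divisible by $a$. So the $a$-th roots of unity, acting through the grading, fix a divisor of $\Spec\C[\Gamma_P]$ pointwise. At a general point of this divisor $\Spec\cR'$ is smooth over $B'$, and hence so is the fixed locus. Thus there are fixed points in nearby fibers, away from the cone point. This is impossible, since the complement of the cone point in such a fiber is a $\Gm$-torsor over a smooth fiber of $\pi$.
\end{proof}

\section{Newton polytopes distinguishing monotone tori}\label{sec:proofs}

This section proves Theorems \ref{thm:main} and \ref{thm:deg}. Our aim is to show that $\cP$ is infinite when $n\geq2$. Subsection \ref{ssec:frames} introduces chambers, Subsection \ref{ssec:lemmata} contains the lemmata about them, and Subsection \ref{ssec:max} proves the two maximum principles. The contradiction is reached in Subsection \ref{ssec:proof}.

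\emph{Until then we assume that $\cP$ is finite.} We fix $d$ such that $\Gamma_P$ is presented in degree $d$ for every $P\in\cP$.

\subsection{Frames and chambers}\label{ssec:frames}
Let $\K=\C((t^\R))$ be the field of Hahn series. It is algebraically closed and henselian, with value group $\R$. We use two kinds of valued ground field $(\kk,\val)$, with residue field $\kappa$:
\begin{itemize}
\item[(a)] $\kk=\K$ with the $t$-adic valuation, and $\kappa=\C$;
\item[(b)] $\kk=\C$ or $\kk=\K$ with the trivial valuation, and $\kappa=\kk$.
\end{itemize}
In both cases $\kk$ is a valued subfield of $\hat\kk=\kappa((\tau^\R))$, where $\tau=t$ in case (a) and $\tau$ is a new variable in case (b). Let $\cO$ be the valuation ring of $\hat\kk$.

\begin{definition}\label{def:frame}
A \emph{frame of type $P$} of a pair $(R,s)$ over $\kk$ is a basis $e=(e_u)_{u\in\Gamma_P}$ of $R$ with $e_u\in R_{\deg u}$ and $e_{ko}=s^k$. For $\xi\in N_\R$ put
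$$\nu_\xi\Big(\sum a_ue_u\Big)=\min_u\big(\val(a_u)+\pr{\xi}{u}\big).$$
We call $\xi$ \emph{admissible} if $\nu_\xi(e_ue_{u'})\geq\pr{\xi}{u+u'}$ for all $u,u'$, and \emph{toric} if
\begin{equation}\label{eq:toric}
\nu_\xi(e_ue_{u'}-e_{u+u'})>\pr{\xi}{u+u'}
\end{equation}
for all $u,u'$. The frame is \emph{toric} if the set $\sigma^\circ$ of toric vectors is non-empty. The closure $\sigma$ of $\sigma^\circ$ is its \emph{chamber}.\hfill$\Box$
\end{definition}

If $\xi$ is admissible, the elements $\hat e_u=\tau^{-\pr{\xi}{u}}e_u$ span an $\cO$-subalgebra of $R\otimes\hat\kk$, and this subalgebra determines $\nu_\xi$. Its reduction $(R^\xi,\bar s)$ modulo the maximal ideal of $\cO$ is a pair over $\kappa$, because every $Z_j$ is closed. We always give $\kappa$ the trivial valuation. The reductions $\bar e_u$ of the $\hat e_u$ form a frame of $R^\xi$. More generally, for $f\neq0$ we write $\bar f$ for the reduction of $\tau^{-\nu_\xi(f)}f$. In case (b), $R^\xi$ has an extra grading in which $\bar e_u$ has weight $\pr{\xi}{u}$.

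An admissible $\xi$ is toric exactly when $\bar e_u\mapsto\chi^u$ is an isomorphism $R^\xi\cong\kappa[\Gamma_P]$. In that case $P$ is equivalent to a member of $\cP$, and $\nu_\xi$ is a valuation because $R^\xi$ is a domain. We call it a \emph{toric valuation}. By continuity, every $\xi\in\sigma$ is admissible and $\nu_\xi$ is a valuation.

Explicitly, \eqref{eq:toric} says that
\begin{equation}\label{eq:ineq}
\val(c)+\pr{\xi}{w-u-u'}>0
\end{equation}
for each non-zero term $ce_w$ of $e_ue_{u'}-e_{u+u'}$. For admissible $\xi$ the left hand side is non-negative, and it vanishes precisely for the terms that survive in $R^\xi$. Consequently, if $\xi\in\sigma$ and $\eta\in\sigma^\circ$, then $\eta-\xi$ is toric for $\bar e$. In particular, $R^\xi$ has a toric frame for every $\xi\in\sigma$.

\subsection{Algebraic lemmata}\label{ssec:lemmata}
By Nakayama's lemma, $R$ is generated in degrees at most $d$ whenever some $R^\xi$ is. This applies to every pair with a toric frame.

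A \emph{truncated frame} of type $P\in\cP$ is a homogeneous basis $(e_u)_{\deg u\leq d}$ of $R_{\leq d}$ with $e_u\in R_{\deg u}$ and $e_{ko}=s^k$. For each $u\in\Gamma_P$ of degree greater than $d$, fix a decomposition of $u$ into elements of degree at most $d$, using $ko=o+\dots+o$. Taking the corresponding products defines the \emph{standard extension} $(e_u)_{u\in\Gamma_P}$ of a truncated frame.

\begin{lemma}\label{lem:extend}
Suppose that $R$ is generated in degrees at most $d$, and that a truncated frame and a vector $\xi$ satisfy \eqref{eq:toric} whenever $\deg(u+u')\leq d$. Then the standard extension is a frame, and $\xi$ is toric for it. The same holds with any larger integer in place of $d$.
\end{lemma}

\begin{proof}
Consider the $\cO$-algebra generated by the $\hat e_u$ with $\deg u\leq d$. Its part of degree $k$ is a finitely generated $\cO$-module spanning $R_k\otimes\hat\kk$, so it is free of rank $\delta_k$. Its reduction is a quotient of $\kappa[\Gamma_P]$ with the same graded dimensions, hence equals $\kappa[\Gamma_P]$. For every $u\in\Gamma_P$ the element $\hat e_u$ reduces to $\chi^u$, and the claim follows from Nakayama's lemma.
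\end{proof}

Thus the chamber of a toric standard extension is a full-dimensional polyhedron, defined by finitely many inequalities with integral linear parts. In case (b) it is a rational cone. The next lemma is where the finiteness of $\cP$ matters. Its proof is an elementary form of the slice construction of \cite{Luna}.

\begin{lemma}\label{lem:finite}
Suppose that $(R,s)$ has a toric frame. Then there is a finite set $\cF(R)$ of toric frames, all standard extensions, with the following properties.
\begin{itemize}
\item[(i)] Every toric valuation equals $\nu_\xi$ for some $e\in\cF(R)$ and some $\xi$ toric for $e$.
\item[(ii)] If a torus $H$ acts algebraically on the graded algebra $R$, fixing $s$, then for each $e\in\cF(R)$ there is a homomorphism $\phi:H\to T$ with $h\cdot e_{(m,k)}=\chi^m(\phi(h))\,e_{(m,k)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $P\in\cP$. The truncated frames of type $P$ form a torsor under the group $G$ of graded changes of basis fixing the vectors indexed by the $ko$. This group acts linearly on $\bA_d$ and contains $T$. Let $x\in\bA_d$ be the table of $\C[\Gamma_P]$. Its stabilizer in $G$ is the group of graded automorphisms of $\C[\Gamma_P]$ fixing $\chi^o$. Such an automorphism extends to the localization $\C[M\oplus\Z]$ at $\chi^o$, so it permutes the monomials of each degree up to scalars. Hence $T$ has finite index in the stabilizer, and the kernel of $\mathfrak g\to\bA_d$, $A\mapsto Ax$, is $\mathfrak t$.

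Choose a $T$-invariant linear complement $S$ to $\mathfrak gx$. Let $U\subset x+S$ be the open set of those $y$ for which the map $\mathfrak g\to\bA_d/S$, $A\mapsto Ay$, is onto. Its kernel contains $\mathfrak t$, and for $y\in U$ it equals $\mathfrak t$ by counting dimensions. Let $\Phi$ be the $\kk$-scheme of truncated frames of $R$ with table in $U$. It is of finite type, $T$ acts freely on it, and all its tangent spaces have dimension $\dim T$. So $\Phi$ is a finite disjoint union of open $T$-orbits.

Choose a $\kk$-point in each orbit, and keep those for which the hypothesis of Lemma \ref{lem:extend} holds for some $\xi$. Their standard extensions, as $P$ ranges over $\cP$, form $\cF(R)$. A torus $H$ as in (ii) acts on $\Phi$ and commutes with $T$. Being connected, it preserves each orbit, which proves (ii).

For (i), let $\xi'$ be toric for a frame $e'$ of type $P$. The table of $\hat e'$ is an $\cO$-point of $\bA_d$ reducing to $x$. The action map $G\times(x+S)\to\bA_d$ is smooth at $(1,x)$. By Hensel's lemma, an element of $G(\cO)$ congruent to $1$ changes the truncation of $\hat e'$ into a point $e''\in\Phi(\hat\kk)$, whose table still reduces to $x$. Hence $e''_{(m,k)}=\chi^m(z)e_{(m,k)}$ for one of the chosen points $e$ and some $z\in T(\hat\kk)$. Define $\xi$ by $\pr{\xi}{m}=-\val\chi^m(z)$. The truncation of $\hat e$ differs from $e''$ by an element of $T(\cO)$, so its table also reduces to $x$. Thus $e\in\cF(R)$ and $\xi$ is toric. Finally, $\hat e$ and $\hat e'$ generate the same $\cO$-algebra, so they define the same valuation.
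\end{proof}

For $e\in\cF(R)$, let $V\subset N_\R$ be the largest linear subspace with $\sigma+V=\sigma$. It is rational. Since all points of $\sigma$ are admissible, $V$ is the common kernel of the vectors $w-u-u'$ such that $e_w$ occurs in $e_ue_{u'}$. So the subtorus of $T$ corresponding to $V$ is the largest one which acts on $(R,s)$ by rescaling the $e_u$. By Lemma \ref{lem:finite}(ii), it contains every torus of automorphisms of $(R,s)$. As a group of automorphisms it is therefore independent of $e$. We denote it by $H(R)$, and define the \emph{complexity}
$$c(R)=n-\dim H(R)=\dim(\sigma/V).$$
An element of $R$ is called \emph{invariant} if it is fixed by $H(R)$, that is, if it only involves those $e_u$ with $\pr{V}{u}=0$.

The following lemma composes two degenerations.

\begin{lemma}\label{lem:compose}
Let $\xi$ be admissible for a frame $e$ of $(R,s)$, with $\xi$ rational in case (b). If $R^\xi$ has a toric frame, then so does $R$.

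Suppose in addition that $f\in R_k$ has $\nu_\xi(f)=0$, and that some toric valuation of $R^\xi$ is negative on $\bar f$. Then there is a toric valuation $\nu$ of $R$ with $\nu(f-as^k)<0$ for all $a\in\kk$.
\end{lemma}

\begin{proof}
Take $b\in\cF(R^\xi)$ and a toric vector $\eta$ for $b$. For the second statement, choose them so that $\nu_\eta(\bar f)<0$. In case (b), Lemma \ref{lem:finite}(ii) applied to the extra grading shows that $b_u$ is homogeneous of weight $\pr{\xi_0}{u}$, for some $\xi_0\in N_\Q$. In case (a) set $\xi_0=0$. Write $b_u=\sum\beta_u^w\bar e_w$ with $\beta_u^w\in\kappa$. In both cases the elements
$$e'_u=\tau^{\pr{\xi_0}{u}}\sum_w\beta_u^w\hat e_w$$
lie in $R$ and form a frame, and $(e',\xi_0)$ defines the same $\cO$-algebra as $(e,\xi)$. We may thus assume that $\bar e=b$.

In \eqref{eq:ineq}, the left hand side is non-negative, and if it vanishes then $\pr{\eta}{w-u-u'}>0$. So for small $\epsilon>0$ the vector $\xi+\epsilon\eta$ satisfies the finitely many inequalities in degrees at most $\max(d,k)$. Lemma \ref{lem:extend} gives a toric frame, and a toric valuation $\nu$ which agrees with $\nu_{\xi+\epsilon\eta}$ in these degrees. Finally, $\bar f$ involves some $\bar e_w$ with $\pr{\eta}{w}<0$. Then $w\neq ko$, and the term of $f-as^k$ indexed by $w$ has value $\epsilon\pr{\eta}{w}<0$.
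\end{proof}

\begin{lemma}\label{lem:volume}
In case (b), suppose that $(R,s)$ has a toric frame. Then $R$ is a normal Gorenstein domain of dimension $n+1$, the ring $R/(s)$ is reduced, and the canonical module of $R$ is generated by an $H(R)$-invariant form $\Theta$ of degree $1$. Define
$$\{f_0,\ldots,f_n\}=\frac{df_0\wedge\dots\wedge df_n}{\Theta}\in R.$$
Then, for $e\in\cF(R)$, $\xi\in\sigma$ and homogeneous $f_i$,
\begin{equation}\label{eq:jacobian}
\nu_\xi(\{f_0,\ldots,f_n\})\geq\nu_\xi(f_0)+\dots+\nu_\xi(f_n).
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi\in\sigma^\circ\cap N$ and form the Rees algebra $\cA=\bigoplus_u\kk[\tau]\hat e_u$. It satisfies $\cA/(\tau)=\kk[\Gamma_P]$ and $\cA[\tau^{-1}]=R[\tau^{\pm1}]$. It is multigraded by the degree, the $H(R)$-weight and the exponent of $\tau$. Adding a large multiple of the degree to the exponent of $\tau$ gives a positive grading. Hence $\cA$ inherits from $\cA/(\tau)$ the properties of being finitely generated, normal and Gorenstein. Likewise, $\cA/(s)$ is reduced, because $s,\tau$ is a regular sequence and $\cA/(s,\tau)$ is reduced. Inverting $\tau$ gives the corresponding properties of $R$.

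Let $\tilde\Theta$ be a multihomogeneous generator of the canonical module of $\cA$. The residue of $\tilde\Theta/\tau$ along $\tau=0$ generates the canonical module of $\kk[\Gamma_P]$. By Subsection \ref{ssec:polytopes}, $\tilde\Theta$ therefore has the multidegree of $s\tau$. It follows that $\tilde\Theta=\Theta\wedge d\tau$, with $\Theta$ as in the statement. The form $\Theta$ is unique up to a scalar, since the units of $R$ are constant.

The elements $F_i=\tau^{-\nu_\xi(f_i)}f_i$ lie in $\cA$, and
$$dF_0\wedge\dots\wedge dF_n\wedge d\tau=\tau^{-\sum\nu_\xi(f_i)}\{f_0,\ldots,f_n\}\,\tilde\Theta.$$
The coefficient of $\tilde\Theta$ must lie in $\cA$, which is \eqref{eq:jacobian}. The inequality extends to all $\xi\in\sigma$ by homogeneity and continuity.
\end{proof}

The last lemma is the source of new polytopes. It uses the standard description of torus actions of complexity one, see \cite{AH}, and is a version of N.~Ilten's interpretation of a mutation as a pencil with two toric fibers \cite{Ilt}.

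\begin{lemma}\label{lem:wall}
In case (b), suppose that $(R,s)$ has a toric frame and that $c(R)=1$. If $f\in R_k\setminus\kk s^k$ is invariant, then some toric valuation is negative on $f$.
\end{lemma}

\begin{proof}
The $n$-dimensional torus $H(R)\times\Gm$ acts faithfully on $\Spec R$, the second factor acting through the degree. Let $\Lambda$ be its character lattice, and let $\la_0=(0,1)$ be the weight of $s$. The rational functions of weight zero form the function field of a smooth projective curve $C$. Choose rational functions $z^\la$ of weight $\la$, multiplicative in $\la\in\Lambda$, with $z^{\la_0}=s$.

For a prime divisor $E\subset\Spec R$ preserved by the torus, and $\varphi\in\kk(C)^*$, we have
$$\ord_E(\varphi z^\la)=\mu_E\ord_p(\varphi)+\ell_E(\la),$$
where $\ell_E:\Lambda\to\Z$ is linear, $\mu_E\in\Z_{\geq0}$ and $p\in C$. We say that $E$ is horizontal if $\mu_E=0$, and that $E$ lies over $p$ otherwise. An open subset of $\Spec R$ is the product of an open subset of $C$ with $\Spec\kk[\Lambda]$. So, apart from finitely many divisors and finitely many points, there is one $E$ over each $p$, and it has $\mu_E=1$ and $\ell_E=0$. By normality, $\varphi z^\la\in R$ if and only if all its orders $\ord_E$ are non-negative. As $R_0=\kk$, some $E$ lies over every point of $C$.

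By Lemma \ref{lem:volume}, the form $\Theta/s$ has weight zero. So it equals $\alpha\wedge d\log z^{\la_1}\wedge\dots\wedge d\log z^{\la_n}$, where $\alpha$ is a rational $1$-form on $C$ and the $\la_i$ form a basis of $\Lambda$. In terms of a local parameter at $p$ and the $z^{\la_i}$, the valuation $\ord_E$ is the monomial valuation given by the primitive vector $(\mu_E,\ell_E)$. The logarithmic volume form in these coordinates thus has a simple pole along $E$. Since $\ord_E\Theta=0$, we obtain
$$\mu_E(\ord_p\alpha+1)=1-\ell_E(\la_0).$$
Here $\ell_E(\la_0)=\ord_E(s)\in\{0,1\}$, because $R/(s)$ is reduced. So horizontal divisors have $\ell_E(\la_0)=1$, and each $p\in C$ is of one of two kinds:
\begin{itemize}
\item[(1)] $\alpha$ has a simple pole at $p$, and $\ell_E(\la_0)=1$ for all $E$ over $p$;
\item[(2)] $\ord_p\alpha=0$, and $\mu_E=1$, $\ell_E(\la_0)=0$ for all $E$ over $p$.
\end{itemize}

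The non-constant function $f/s^k\in\kk(C)$ has a pole. This pole is of the first kind, since $f$ is regular. Thus $\alpha$ has a pole and no zeros, so $C=\bP^1$ and there are exactly two points of the first kind. Choose a coordinate $x$ in which they are $0$ and $\infty$, and $f/s^k$ has a pole at $0$.

For $q\in\kk^*$, let $\psi_q(\la)$ be the minimum of $\ell_E(\la)$ over the divisors $E$ above $q$. For $(\la,i)\in\Lambda\oplus\Z$ put
$$e_{(\la,i)}=x^i\prod_{q\in\kk^*}(1-x/q)^{-\psi_q(\la)}\,z^\la.$$
Every element of $R$ of weight $\la$ is $e_{(\la,0)}$ times a Laurent polynomial in $x$, and the divisors over $0$ and $\infty$ bound the lowest and highest exponents of this polynomial. Hence $R$ has a basis consisting of those $e_{(\la,i)}$ for which the following finitely many integral linear forms are non-negative:
\begin{align*}
&\ell_E(\la),&&E\text{ horizontal};\\
&\ell_E(\la)+\mu_Ei,&&E\text{ over }0;\\
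&\ell_E(\la)+\mu_E\Big(\sum_{q\in\kk^*}\ell_{E_q}(\la)-i\Big),&&E\text{ over }\infty,\ \text{any choice of }E_q\text{ over each }q.
\end{align*}
Each form takes the value $1$ at $(\la_0,0)$. Identify $\Lambda\oplus\Z$ with $M\oplus\Z$, respecting degrees and sending $(\la_0,0)$ to $o$. The forms become $\pr{v}{m}+k$ with $v\in N$. Since $R_0=\kk$, the convex hull $P'$ of these vectors $v$ contains the origin in its interior. Also $e_{(k\la_0,0)}=s^k$, so our basis is a frame of type $P'$.

The functions $\psi_q$ are superadditive. Therefore $e_ue_{u'}$ equals $e_{u+u'}$ times a polynomial in $x$ with constant term $1$. So the functional $\xi:(\la,i)\mapsto i$ is toric, and $\nu_\xi(f)=\ord_0(f/s^k)<0$.
\end{proof}

\subsection{Two maximum principles}\label{ssec:max}
The first principle is a Liouville theorem: a function $f/s^k$ with no pole along any toric valuation is constant.

\begin{prop}\label{prop:liouville}
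In case (b), suppose that $(R,s)$ has a toric frame. If $f\in R_k\setminus\kk s^k$, then some toric valuation is negative on $f$.
\end{prop}

\begin{proof}
Call a non-zero homogeneous $g\in R$ \emph{bounded} if all toric valuations are non-negative on it. By Lemma \ref{lem:finite} and continuity, this means that $\nu_\xi(g)\geq0$ on the chamber of each $e\in\cF(R)$. A bounded element is invariant, because $V\subset\sigma$. We show by induction on $c(R)$ that bounded elements are scalar multiples of powers of $s$. For $c(R)=0$ this holds for all homogeneous invariant elements, and for $c(R)=1$ it is Lemma \ref{lem:wall}.

Let $c(R)\geq2$. For each $e\in\cF(R)$, the pointed cone $\sigma/V$ has at least two extremal rays. Choose a rational vector $\rho\in\sigma$ generating each of them, and call these vectors the \emph{rays of $e$}. A homogeneous invariant $g\neq0$ is bounded if and only if $\nu_\rho(g)\geq0$ for all rays of all $e\in\cF(R)$. We claim:
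\begin{itemize}
\item[$(*)$] If $g\in R_j$ is bounded and $\nu_\rho(g)=0$ for one ray $\rho$ of $e$, then $e_{jo}$ occurs in $g$. Consequently $\nu_{\rho'}(g)=0$ for every ray $\rho'$ of $e$.
\end{itemize}
Indeed, $R^\rho$ has a toric frame. The torus corresponding to $V+\R\rho$ acts on it, so $c(R^\rho)<c(R)$. By Lemma \ref{lem:compose}, $\bar g$ is bounded. By induction it is a multiple of $\bar s^j$, which proves $(*)$.

Suppose that $f\in R_k\setminus\kk s^k$ is bounded. Let $a_e$ be the coefficient of $s^k$ in the expansion of $f$ in the frame $e$. Then $f-a_es^k$ is bounded, and by $(*)$ it has positive value on each ray of $e$. Hence
$$g=\prod_{e\in\cF(R)}(f-a_es^k)$$
has $\nu_\rho(g)>0$ for every ray of every frame in $\cF(R)$.

For each ray, $q_\rho(h)=\nu_\rho(h)/\nu_\rho(g)$ defines a homomorphism to $\Q$ from the multiplicative monoid of non-zero homogeneous invariant elements. Every $m\in M$ annihilated by $V$ indexes an invariant element $e_{(m,j)}$ for large $j$. Evaluating on these elements shows that each $q_\rho$ takes a negative value, and that $q_\rho\neq q_{\rho'}$ for distinct rays $\rho,\rho'$ of the same frame.

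Choose finitely many elements witnessing these facts. A product of their powers, with exponent vector in a suitable open cone and outside finitely many hyperplanes, gives an element $h$ such that $\min_\rho q_\rho(h)<0$, and $q_\rho(h)\neq q_{\rho'}(h)$ for any two distinct rays of the same frame. Write $\min_\rho q_\rho(h)=-a/b$ with $a,b$ positive integers, the minimum being over all rays of all frames. Then
$$\nu_\rho(g^ah^b)=\nu_\rho(g)\,\big(a+b\,q_\rho(h)\big)\geq0$$
for every ray, so $g^ah^b$ is bounded. Its value is zero on some ray and positive on the other rays of the same frame. This contradicts $(*)$.
\end{proof}

The second principle removes the valuation from the ground field.

\begin{prop}\label{prop:max}
If a pair $(R,s)$ over $\K$ has a toric frame for the $t$-adic valuation, then it has a toric frame for the trivial valuation of $\K$.
\end{prop}

\begin{proof}
We use induction on $c(R)$, with $\cF(R)$ and its chambers taken for the $t$-adic valuation. If $c(R)=0$, then $R$ is a domain graded by some $\Gamma_P$, with one-dimensional pieces. Choose elements $z^u\in\Frac R$ of weight $u$, multiplicative in $u\in M\oplus\Z$, with $z^o=s$. Then $(z^u)_{u\in\Gamma_P}$ is the required frame.

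Let $c(R)\geq1$. We first show that $\sigma/V$ is non-compact for some $e\in\cF(R)$. Suppose otherwise, and choose an invariant $f\in R_k\setminus\K s^k$. For $e\in\cF(R)$ write $f=\sum a_ue_u$, and for $\xi\in\sigma$ set
$$F(\nu_\xi)=\max_{a\in\K}\nu_\xi(f-as^k)=\min_{u\neq ko}\big(\val(a_u)+\pr{\xi}{u}\big).$$
This number depends only on the valuation $\nu_\xi$, and it is a continuous function on $\sigma/V$. So $F$ attains a minimum over the finitely many chambers, say at $(e,\xi)$. Subtract a multiple of $s^k$ from $f$ and rescale by a power of $t$, so that $a_{ko}=0$ and $\nu_\xi(f)=0$ for this $(e,\xi)$. The minimum of $F$ is now $0$, and $\bar f\in R^\xi$ is not a multiple of $\bar s^k$.

By Proposition \ref{prop:liouville}, some toric valuation of $R^\xi$ is negative on $\bar f$. Lemma \ref{lem:compose} then gives a toric valuation $\nu$ of $R$ with $F(\nu)<0$. By Lemma \ref{lem:finite}(i), $\nu$ comes from one of the chambers, which contradicts minimality.

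Hence there are $e\in\cF(R)$ and a rational vector $\rho\notin V$ with $\sigma+\R_{\geq0}\rho\subset\sigma$. All points of $\sigma$ are admissible, so $\pr{\rho}{w-u-u'}\geq0$ whenever $e_w$ occurs in $e_ue_{u'}$. In other words, $\rho$ is admissible for the trivial valuation of $\K$. Let $R'$ be the corresponding reduction. It is the pair over $\K$ obtained by discarding the terms with $\pr{\rho}{w-u-u'}>0$ from the products.

Discarding these terms preserves the inequalities \eqref{eq:ineq}, so $R'$ has a toric frame for the $t$-adic valuation. The torus corresponding to $V+\R\rho$ acts on it, so $c(R')<c(R)$. By induction, $R'$ has a toric frame for the trivial valuation. By case (b) of Lemma \ref{lem:compose}, so does $R$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:deg}}\label{ssec:proof}
It remains to contradict Proposition \ref{prop:max}. The computation below reflects the known correspondence between degenerations of a log Calabi--Yau pair and its log canonical places, see \cite{ABB}. For chambers of such places on del Pezzo surfaces, see \cite{Peng}.

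\begin{proof}[Proof of Theorem \ref{thm:deg}]
By Lemma \ref{lem:realize}, it suffices to show that $\cP$ is infinite. Suppose that it is finite.

A local parameter at $0\in B$ gives embeddings $\cO_{B,0}\subset\C[[t]]\subset\K$. Then $R=\cR\otimes\K$ is the anticanonical ring of the smooth Fano variety $Y=\cX\times_B\Spec\K$. The elements of $\cR_1\otimes\cO_{B,0}$ which reduce to $\chi^o\in\C[\Gamma_{P_0}]$ are Zariski dense in $R_1$. By Bertini's theorem we can choose such an element $s$ whose divisor $D\subset Y$ is smooth outside the base locus of $|-K_Y|$. Lift the monomials of $\C[\Gamma_{P_0}]$ to $\cR\otimes\cO_{B,0}$, using $s^k$ for $\chi^{ko}$. This gives a frame of $(R,s)$ for which $\xi=0$ is toric in the $t$-adic valuation. By Proposition \ref{prop:max}, $(R,s)$ has a toric frame for the trivial valuation. From now on $\K$ carries the trivial valuation.

Take $e\in\cF(R)$, of type $P$, and choose $\xi\in\sigma^\circ$ which is injective as a function on $M_\Q$. Extend $\nu=\nu_\xi$ to $\Frac R$. Its value group is $\pr{\xi}{M}$. Two elements of $R_k$ with the same value have the same leading basis vector, so the restriction of $\nu$ to $\K(Y)$ has residue field $\K$. Its center on $Y$ is therefore a closed point $p$.

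Let $y$ be a local equation of $D$ at $p$, and let $m_0$ be the vertex of $\Delta_P$ at which $\xi$ is minimal. For sufficiently divisible $k$, we have $km_0\in M$ and $-kK_Y$ is globally generated. Computing the minimum of $\nu(f/s^k)$ over $f\in R_k$ in the frame, and then in a local trivialization at $p$, gives
$$k\pr{\xi}{m_0}=-k\,\nu(y).$$
The left hand side is negative, so $p\in D$. Moreover $\pr{\xi}{m_0}$ lies in the value group, so $m_0\in M$. The section $z=e_{(m_0,1)}$ of $-K_Y$ satisfies $\nu(yz/s)=0$, and hence does not vanish at $p$. Thus $p$ is not a base point, and $D$ is smooth at $p$.

Complete $y_1=s/z$ to a system of local coordinates $y_1,\ldots,y_n$ vanishing at $p$, of the form $y_i=f_i/z^k$ with $f_i\in R_k$. Then $\nu(y_i)>0$ for all $i$, and $\nu(y_1)=-\nu(z)$. The locus $\{z\neq0\}$ in $\Spec R$ is the product of $\Gm$ with the locus $\{z\neq0\}$ in $Y$. Since $\Theta$ is a generator of degree $1$, we have $\Theta=\theta\,dz\wedge dy_1\wedge\dots\wedge dy_n$ for a unit $\theta\in\cO_{Y,p}$. Therefore $\{z,f_1,\ldots,f_n\}=z^{nk}/\theta$, and \eqref{eq:jacobian} reads
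$$nk\,\nu(z)\geq\nu(z)+\sum_{i=1}^n\big(\nu(y_i)+k\,\nu(z)\big).$$
This simplifies to $\nu(y_2)+\dots+\nu(y_n)\leq0$, which is false because $n\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:deg}, $X$ has toric degenerations with infinitely many inequivalent Fano polytopes. By Lemma \ref{lem:LZ}, we can select a sequence $P_i$ of them whose numbers of lattice points strictly increase. Proposition \ref{prop:newton} gives monotone tori $L_i\subset X$ with $\Newt(W_{L_i})$ equivalent to $P_i$.
\end{proof}

\section{Two consequences}\label{sec:final}

We close with an algebraic consequence of Theorem \ref{thm:deg} and with the examples announced in the introduction.

\subsection{Unbounded Gorenstein index}
The Gorenstein indices of the Markov planes $\bP(a^2,b^2,c^2)$ tend to infinity. The same behavior occurs in general.

\begin{cor}
Let $X$ be a Fano manifold of dimension at least two which admits a toric degeneration. Then the Gorenstein indices of the central fibers of its toric degenerations are unbounded.
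\end{cor}

\begin{proof}
Otherwise there is an $r$ such that $-rK_{X_P}$ is Cartier for all $P\in\cP$. Each $r\Delta_P$ is then a lattice polytope with exactly $\delta_r$ lattice points and with the origin in its interior. By Lemma \ref{lem:LZ} the set $\cP$ would be finite, and we showed in Subsection \ref{ssec:proof} that it is not.
\end{proof}

\subsection{Examples}
\begin{proof}[Proof of Corollary \ref{cor:examples}]
By Remark \ref{rem:auto} and Theorem \ref{thm:main}, it suffices to have one flat degeneration to a normal toric variety, polarized by a multiple of the anticanonical class. For (i), such degenerations are due to C.~Manon \cite{Man}; see \cite{BGM} for the form used here. For (ii), V.~Alexeev and M.~Brion \cite{AB} prove that every polarized spherical variety degenerates to a normal toric variety, compatibly with a multiple of the polarization. For (iii), N.~Ilten, J.~Lewis and V.~Przyjalkowski \cite{ILP} construct a degeneration to a toric Fano variety for each deformation family.
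\end{proof}

Products of toric degenerations are toric degenerations, so the conclusion also holds for all products of these manifolds with each other and with copies of $\C\bP^1$. Our argument needs one degeneration to start from, and it says nothing about Fano manifolds that have none.

\begin{thebibliography}{DTVW}

\bibitem[AB]{AB} V.~Alexeev and M.~Brion, \emph{Toric degenerations of spherical varieties}, Selecta Math. 10 (2004).

\bibitem[AH]{AH} K.~Altmann and J.~Hausen, \emph{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006).

\bibitem[ABB+]{ABB} K.~Ascher, D.~Bejleri, H.~Blum, K.~DeVleming, G.~Inchiostro, Y.~Liu and X.~Wang, \emph{Moduli of boundary polarized Calabi--Yau pairs}, arXiv:2307.06522.

\bibitem[Aur]{Aur} D.~Auroux, \emph{Infinitely many monotone Lagrangian tori in $\R^6$}, Invent. Math. 201 (2015).

\bibitem[BGM]{BGM} P.~Belmans, S.~Galkin and S.~Mukhopadhyay, \emph{Graph potentials and symplectic geometry of moduli spaces of vector bundles}, arXiv:2206.11584.

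\bibitem[BH]{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[CSC]{CSC} O.~Capovilla-Searle and R.~Casals, \emph{On Newton polytopes of Lagrangian augmentations}, arXiv:2306.03888.

\bibitem[CHW]{CHW} S.~Chanda, A.~Hirschi and L.~Wang, \emph{Infinitely many monotone Lagrangian tori in higher projective spaces}, arXiv:2307.06934.

\bibitem[CO]{CO} C.-H.~Cho and Y.-G.~Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem[CKKP]{CKKP} Y.~Cho, M.~Kim, Y.~Kim and E.~Park, \emph{Cluster algebras and monotone Lagrangian tori}, arXiv:2401.00252.

\bibitem[DTVW]{DTVW} L.~Diogo, D.~Tonkonog, R.~Vianna and W.~Wu, \emph{An open-string quantum Lefschetz formula: monotone case}, arXiv:2612.15246.

\bibitem[EP]{EP} Y.~Eliashberg and L.~Polterovich, \emph{The problem of Lagrangian knots in four-manifolds}, Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

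\bibitem[Fra]{Fra} U.~Frauenfelder, \emph{Gromov convergence of pseudoholomorphic disks}, J. Fixed Point Theory Appl. 3 (2008).

\bibitem[GM]{GM} S.~Galkin and G.~Mikhalkin, \emph{Singular symplectic spaces and holomorphic membranes}, arXiv:2203.10043.

\bibitem[GU]{GU} S.~Galkin and A.~Usnich, \emph{Mutations of potentials}, preprint IPMU 10-0100, 2010.

\bibitem[HP]{HP} P.~Hacking and Y.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).

\bibitem[Ilt]{Ilt} N.~Ilten, \emph{Mutations of Laurent polynomials and flat families with toric fibers}, SIGMA 8 (2012).

\bibitem[ILP]{ILP} N.~Ilten, J.~Lewis and V.~Przyjalkowski, \emph{Toric degenerations of Fano threefolds giving weak Landau--Ginzburg models}, J. Algebra 374 (2013).

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

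\bibitem[LZ]{LZ} J.~Lagarias and G.~Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. 43 (1991).

\bibitem[Lun]{Luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Man]{Man} C.~Manon, \emph{Coordinate rings for the moduli stack of $SL_2(\C)$ quasi-parabolic principal bundles on a curve and toric fiber products}, J. Algebra 365 (2012).

\bibitem[PT]{PT} J.~Pascaleff and D.~Tonkonog, \emph{The wall-crossing formula and Lagrangian mutations}, Adv. Math. 361 (2020).

\bibitem[Pen]{Peng} J.~Peng, \emph{$\Gm$-equivariant degenerations of del Pezzo surfaces}, arXiv:2503.06612.

\bibitem[Via1]{V1} R.~Vianna, \emph{Infinitely many exotic monotone Lagrangian tori in $\C\bP^2$}, J. Topol. 9 (2016).

\bibitem[Via2]{V2} R.~Vianna, \emph{Infinitely many monotone Lagrangian tori in del Pezzo surfaces}, Selecta Math. 23 (2017).

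\end{thebibliography}

\end{document}
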